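\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\area}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Heat content isoperimetry for nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Steinerberger's conjectured isoperimetric inequality for the heat content, in the class of nodal domains of Laplace eigenfunctions. On any closed Riemannian manifold of dimension $n\geq 2$, we prove that a nodal domain $\Omega$ with eigenvalue $\lambda$ satisfies
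\[
Q_\Omega(t)\leq C\,\big(\log(2+\lambda)\big)^{n-2}\sqrt{t}\;\area(\partial\Omega),\qquad\forall\,t>0.
\]
We show that the logarithmic factor is attained by spherical harmonics, at time $t=1/\lambda$. Thus the conjectured inequality holds for nodal domains on surfaces, and fails for nodal domains in every higher dimension.

We also obtain the sharp lower bound $c\sqrt\lambda\,(\log(2+\lambda))^{2-n}$ for the Cheeger constant of a nodal domain, which is the form taken by Yau's lower bound for a single domain. The main tool is a local isoperimetric inequality for subsets of the positivity set of a solution of an elliptic equation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\geq2$. For an open set $\Omega\subset M$, let $p_\Omega$ solve
\[
\begin{aligned}
(\partial_t-\Delta)p_\Omega&=0&&\text{in }(0,\infty)\times\Omega,\\
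p_\Omega&=1&&\text{on }(0,\infty)\times\partial\Omega,\\
p_\Omega&=0&&\text{on }\{0\}\times\Omega.
\end{aligned}
\]
More precisely, $p_\Omega(t,\cdot)=1-e^{t\Delta_\Omega}1$, where $\Delta_\Omega$ is the Dirichlet Laplacian. The \emph{heat content}
\[
Q_\Omega(t)=\int_\Omega p_\Omega(t,x)\,dx
\]
is the amount of heat absorbed, up to time $t$, by a cold body whose boundary is held at unit temperature.

When $\partial\Omega$ is smooth, $Q_\Omega(t)$ is asymptotic to $2\sqrt{t/\pi}\,\area(\partial\Omega)$ as $t\to0$, see \cite{vdBD89,vdBG94}. Bounds valid for all times, under curvature assumptions, were obtained in \cite{Sav98}. In \cite{Ste14}, Steinerberger conjectured an inequality of the form
\begin{equation}\label{eq:conj}
Q_\Omega(t)\leq C\sqrt t\;\area(\partial\Omega),\qquad C=C(M,g),
\end{equation}
which he called \emph{heat content isoperimetry}. Some restriction on $\Omega$ or $t$ is necessary, as one sees by removing a small ball from $M$. The application proposed in \cite{Ste14} is to nodal domains, that is, connected components of $\{\varphi\neq0\}$, where
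\[
-\Delta\varphi=\lambda\varphi,\qquad\lambda>0,
\]
at the time $t=1/\lambda$. We refer to \cite{GM18} for further uses of the heat flow on nodal domains.

Let us recall why this case is of interest. The first Dirichlet eigenvalue of a nodal domain is $\lambda$, so that the spectral theorem gives
\begin{equation}\label{eq:lower}
Q_\Omega(1/\lambda)\geq(1-e^{-1})\,|\Omega|.
\end{equation}
Hence \eqref{eq:conj} would imply $\area(\partial\Omega)\geq c\sqrt\lambda\,|\Omega|$ for each nodal domain. The sum of these inequalities is the lower bound in Yau's conjecture on the size of the nodal set. The latter was proved by Donnelly and Fefferman \cite{DF88} for analytic metrics, and by Logunov \cite{Log18} for smooth ones. Their theorems do not say how the nodal set is shared among the nodal domains.

\subsection{Heat content of nodal domains}

Our first result is that \eqref{eq:conj} holds for nodal domains, up to a logarithmic factor which disappears on surfaces.

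\begin{thm}\label{t:heat}
There exists $C=C(M,g)$ such that every nodal domain $\Omega$ of an eigenfunction with eigenvalue $\lambda>0$ satisfies
\[
Q_\Omega(t)\leq C\,\big(\log(2+\lambda)\big)^{n-2}\sqrt t\;\area(\partial\Omega),\qquad\forall\,t>0.
\]
\end{thm}

The same proof controls the Cheeger constant $h(\Omega)=\inf P(E)/|E|$, where $P$ is the perimeter and $E$ ranges over the subsets of $\Omega$ of positive measure.

\begin{thm}\label{t:cheeger}
There exists $c=c(M,g)>0$ such that, for every $\Omega$ as in Theorem \ref{t:heat},
\[
\frac{\area(\partial\Omega)}{|\Omega|}\geq h(\Omega)\geq\frac{c\,\sqrt\lambda}{\big(\log(2+\lambda)\big)^{n-2}}.
\]
\end{thm}

\begin{rmk}
Theorem \ref{t:cheeger} reverses Cheeger's inequality $h(\Omega)\leq2\sqrt\lambda$. Versions of both theorems follow from Mangoubi's local asymmetry estimate \cite{Man08} and the relative isoperimetric inequality, but for $n\geq3$ they lose a positive power of $\lambda$. We are not aware of any better previous bound. Logarithmic bounds are known for a different quantity, the inner radius, by work of Charron and Mangoubi \cite{CM23} and Charron \cite{Cha26a}. The latter paper also constructs nodal domains on flat tori with inner radius $o(\lambda^{-1/2})$.
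\end{rmk}

We briefly describe the proof. The heat content is controlled by the volume of the strips $\{x\in\Omega\mid\dist(x,\partial\Omega)<r\}$, and these are estimated by a local inequality, Theorem \ref{t:local}. If a set on which $\varphi>0$ almost fills a ball centered at a zero, and has very small perimeter, we show that $\varphi$ grows doubly exponentially across the ball. This contradicts the Donnelly--Fefferman doubling bound. Such an iteration, based on the propagation of smallness of Logunov and Malinnikova \cite{LM18}, was used in \cite{CM23} around a point where $|\varphi|$ attains its maximum over $\Omega$. We have to work around an arbitrary boundary point, where no such normalization is available. We replace it with Lemma \ref{l:transfer}, which compares the values of $\varphi$ along lines. That lemma uses the very inequality that we are proving, and the argument is closed by working in a nearly extremal ball.

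\subsection{Sharpness}

In dimension at least three, the logarithmic factor cannot be improved.

\begin{thm}\label{t:sharp}
Let $n\geq3$. There exists $C=C(n)$ such that, for every sufficiently large integer $\ell$, some spherical harmonic on the round sphere $\Sph^n$, with eigenvalue $\lambda=\ell(\ell+n-1)$, has a nodal domain $\Omega$ with smooth boundary satisfying
\[
\frac{\area(\partial\Omega)}{|\Omega|}\leq\frac{C\sqrt\lambda}{(\log\lambda)^{n-2}},
\qquad
Q_\Omega(1/\lambda)\geq\frac{(\log\lambda)^{n-2}}{C}\,\lambda^{-1/2}\,\area(\partial\Omega).
\]
In particular, \eqref{eq:conj} is false for nodal domains at $t=1/\lambda$, in every dimension $n\geq3$.
\end{thm}

The domain is obtained from a large cube by removing a network of tubes with small area and large capacity, as in the crushed ice problem \cite{RT75}. To turn it into a nodal domain, we extend its first Dirichlet eigenfunction across the boundary and approximate it by a global eigenfunction. This scheme appears, in qualitative form, in \cite{CS14,EPT18}. See also \cite{Cha26b} for approximation by Bessel sums and toral eigenfunctions in dimension three. We quantify it by duality and three-ball inequalities, as in \cite{RS19}. The exact power of the logarithm comes from the choice of the widths of the tubes.

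\begin{rmk}
Theorem \ref{t:sharp} concerns the round sphere. We do not claim that the logarithmic loss occurs on every manifold.
\end{rmk}

\paragraph{Structure of the paper.} Section \ref{s:prel} collects the known results that we use. Section \ref{s:local} contains the local inequality, from which Theorems \ref{t:heat} and \ref{t:cheeger} are deduced in Section \ref{s:global}. The perforated domain is built in Section \ref{s:domain}, and Theorem \ref{t:sharp} is proved in Section \ref{s:sphere}.

\section{Preliminaries}\label{s:prel}

The letters $c,C$ denote positive constants which may change from line to line. If $B$ is a ball or a cube, $sB$ is its concentric dilation by the factor $s$.

\subsection{Sets of finite perimeter}

We refer to \cite{AFP00} for the following facts. We write $P(E,U)$ for the perimeter of a measurable set $E$ in $U$. One has $P(E)\leq\area(\partial E)$. On a Euclidean ball $B$ of radius $r$, the relative isoperimetric inequality gives
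\begin{equation}\label{eq:relisop}
\min\{|B\cap E|,\,|B\setminus E|\}\leq Cr\,P(E,B).
\end{equation}
The same holds for geodesic balls of $M$, with $C=C(M,g)$, see \cite{Bus82}. Finally, consider the segments crossing an open unit cube $K$ in a given coordinate direction, with the $(n-1)$-dimensional measure on their feet. By slicing, those which are not contained in $E$, up to a null set, have measure at most
\begin{equation}\label{eq:slicing}
P(E,K)+|K\setminus E|.
\end{equation}

\subsection{Doubling index and propagation of smallness}\label{s:doubling}

Fix $\Gamma\geq1$. By a \emph{solution} in a ball $B\subset\R^n$ of radius $r$ we mean a function $u\not\equiv0$ satisfying $\mathrm{div}(A\nabla u)=0$ in a slightly larger ball, where $A$ is symmetric, $\Gamma^{-1}\leq A\leq\Gamma$, and $A$ has Lipschitz constant at most $\Gamma/r$. This notion is stable under rescaling and under restriction to smaller balls. Until the end of Section \ref{s:local}, constants depend only on $n$ and $\Gamma$, unless otherwise indicated.

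The \emph{doubling index} $N(B)$ is the least number $N\geq e$ such that
\[
\sup_{2B'}|u|\leq e^N\sup_{B'}|u|\qquad\text{for every ball $B'$ with }2B'\subset B.
\]
It is monotone with respect to inclusion. By the almost monotonicity of the frequency \cite{GL86} and the three-ball inequality, it is finite, and
\begin{equation}\label{eq:index}
N(\tfrac12B)\leq C\left(1+\log\frac{\sup_B|u|}{\sup_{\frac12B}|u|}\right).
\end{equation}
For a cube $q$ of side $s(q)$, we also set
\[
N^*(q)=\sup_{x\in q,\;r\leq s(q)}\log\frac{\sup_{B(x,10nr)}|u|}{\sup_{B(x,r)}|u|}.
\]
We need the following two results, which are \cite[Thm.\ 2.1]{LM18} and \cite[Lemma A]{LM18}. The second one originates in \cite{Log18}.

\begin{thm}[Logunov, Malinnikova]\label{t:LM}
There exist $\gamma\in(0,1)$, $C,N_0\geq1$, $s_0>0$ and an integer $b\geq2$ such that every solution $u$ in a ball $B$ of radius $r$ has the following properties.
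\begin{itemize}
\item[(i)] If $G\subset\frac12B$ and $|G|\geq\frac12|\frac12B|$, then $\sup_{\frac12B}|u|\leq C(\sup_G|u|)^\gamma(\sup_B|u|)^{1-\gamma}$.
\item[(ii)] Let $q$ be a cube with $s(q)<s_0r$ and $20nq\subset B$, divided into $b^n$ equal cubes $q'$. Then at most $\frac12b^{n-1}$ of them satisfy $N^*(q')\geq\max\{\frac12N^*(q),N_0\}$.
\end{itemize}
\end{thm}

From now on, $K=(-\frac12,\frac12)^n$, $R_0=100n^2$ and $U=B(0,R_0)$. We use (ii) in the following iterated form.

\begin{lem}\label{l:count}
Let $u$ be a solution in $U$ with $N(U)\leq\nu$, and let $\eps\in(0,1)$. Then $3K$ can be divided into equal cubes of side $\rho\leq\frac12$, with $\log(1/\rho)\leq C_\eps\log\nu$, in such a way that at most $\eps\rho^{1-n}$ of them satisfy $N^*(q)>N_0$.
\end{lem}

\begin{proof}
Fix $p$ with $2^{-p}b\leq\frac14$. Divide $3K$ into $b^{jn}$ equal cubes, and let $\Sigma_j$ be the sum of $N^*(q)^p$ over those with $N^*(q)>N_0$. Since $N^*$ is monotone, Theorem \ref{t:LM}(ii) gives
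\[
\Sigma_{j+1}\leq\left(\tfrac12b^{n-1}+2^{-p}b^n\right)\Sigma_j\leq\tfrac34b^{n-1}\Sigma_j
\]
for all $j$ larger than a constant. Moreover $N^*(3K)\leq C\nu$. Hence $\Sigma_j\leq C\nu^p(3/4)^jb^{j(n-1)}$, and it suffices to take $j$ of order $C_\eps\log\nu$.
\end{proof}

\section{A local isoperimetric inequality}\label{s:local}

In this section $u$ is a solution, $Z=\{u\leq0\}$, and $E$ is any measurable subset of $\{u>0\}$.

\begin{thm}\label{t:local}
Let $u$ be a solution in $B=B(x,r)$, with $x\in Z$. Then
\[
|E\cap B|\leq C\,\big(\log N(B)\big)^{n-2}\,r\,P(E,B).
\]
\end{thm}

We prepare the proof with two lemmas. The first is a version of the classical growth lemma of Landis.

\begin{lem}\label{l:growth}
Under the hypotheses of Theorem \ref{t:local}, let $\mathcal M=\sup_B|u|/\sup_{\frac14B}|u|$. Then
\[
|B|\leq C\mathcal M^2\,|B\setminus E|\qquad\text{and}\qquad|E\cap B|\leq C\mathcal M^2\,r\,P(E,B).
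\]
\end{lem}

\begin{proof}
The negative part $u^-$ is a subsolution which vanishes on $E$. By local boundedness, $a:=\sup_{\frac12B}u^-\leq C(|B\setminus E|/|B|)^{1/2}\sup_B|u|$. The function $u+a$ is non-negative on $\frac12B$ and is at most $a$ at $x$. Harnack's inequality then gives $\sup_{\frac14B}|u|\leq Ca$, which proves the first claim. The second follows from the first and \eqref{eq:relisop}.
\end{proof}

The next lemma says that, where $E$ has small perimeter, the typical values of $\log u$ vary much less than the doubling index would allow.

\begin{lem}\label{l:transfer}
For every $\eps\in(0,1)$ there exist $\eta_\eps,C_\eps>0$ with the following property. Let $u$ be a solution in $U$ with $N(U)\leq\nu$. Assume that $P(E,U)+|K\setminus E|\leq\eta\leq\eta_\eps$, and that, for some $\Theta>0$,
\begin{equation}\label{eq:apriori}
|E\cap B(x,s)|\leq\Theta(\log\nu)^{n-2}s\,P(E,B(x,s))
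\end{equation}
whenever $x\in Z$ and $B(x,s)\subset U$. Then, outside a set of pairs $(z,z')\in K\times K$ of measure at most $\eps$,
\[
|u(z')|\leq e^T|u(z)|,\qquad\text{where }T=C_\eps(1+\Theta\eta)(\log\nu)^{n-1}.
\]
\end{lem}

\begin{proof}
It is enough to obtain an exceptional set of measure $C\eps$, assuming $\eta\leq\eps$. Let $\rho$ be given by Lemma \ref{l:count}, and set $d=\min\{1,\dist(\cdot,Z)\}$. For $s\leq1$, cover $K\cap\{d<s\}$ by balls of radius $2s$, centered in $Z\cap3K$ and with bounded overlap. By \eqref{eq:apriori},
\[
|E\cap K\cap\{d<s\}|\leq C\Theta\eta(\log\nu)^{n-2}s.
\]
Harnack's inequality and the interior gradient estimate give $|\nabla\log u|\leq C/d$ on $K\setminus Z$. Summing over dyadic values of $s$, we obtain
\begin{equation}\label{eq:gradlog}
\int_{E\cap K\cap\{d\geq\rho\}}|\nabla\log u|\leq C_\eps(1+\Theta\eta)(\log\nu)^{n-1}.
\end{equation}

Fix a coordinate direction. Among the segments crossing $K$ in this direction, we discard four families, each of measure at most $C\eps$.

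First, we discard the segments which are not contained in $E$ up to a null set, using \eqref{eq:slicing}. Second, we discard those passing within distance $\rho$ of a cube $q$ of Lemma \ref{l:count} with $N^*(q)>N_0$.

Third, we discard the remaining segments which meet $\{d<\rho\}$. To estimate their measure, choose a point $x_q\in q\cap Z$ in each cube $q$ which meets $Z$ and satisfies $N^*(q)\leq N_0$. Put $B_q=B(x_q,4\sqrt n\rho)$. Each of these segments has length at least $\rho$ inside some $E\cap B_q$. Lemma \ref{l:growth} applies to $B_q$ with $\mathcal M\leq e^{N_0}$, and the balls $B_q$ have bounded overlap. The measure of the third family is therefore at most
\[
\rho^{-1}\sum_q|E\cap B_q|\leq C\sum_qP(E,B_q)\leq C\eta.
\]

Fourth, we discard the remaining segments on which the integral of $|\nabla\log u|$ exceeds $T/n$. By \eqref{eq:gradlog} they have measure at most $\eps$, if the constant in $T$ is large enough.

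On every other segment, $u$ is positive and $\log u$ oscillates by at most $T/n$. Join $z$ to $z'$ by changing one coordinate at a time. When $(z,z')$ is uniformly distributed in $K\times K$, each of the $n$ legs lies on a uniformly distributed segment. Hence, outside a set of pairs of measure $C\eps$, no leg lies on a discarded segment.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
We may assume $P(E,B)<\infty$. Let $\Theta$ be the least number such that
\begin{equation}\label{eq:Theta}
|E\cap B'|\leq\Theta\,\big(\log N(B')\big)^{n-2}r'\,P(E,B')
\end{equation}
for every ball $B'=B(x',r')\subset B$ with $x'\in Z$. It is finite by Lemma \ref{l:growth}. We assume that $\Theta$ is larger than a suitable constant, and derive a contradiction.

\medskip\noindent\emph{Step 1: a nearly extremal ball.}
Choose a ball for which \eqref{eq:Theta} fails with $\Theta/2$ in place of $\Theta$. After restricting and rescaling, we may assume that this ball is $B=B(0,1)$. Inequality \eqref{eq:Theta} still holds in its sub-balls. Write $N=N(B)$, and let $\mu$ be the perimeter measure of $E$ restricted to $B$. Then
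\begin{equation}\label{eq:small}
\mu(B)\leq2\Theta^{-1}(\log N)^{2-n}|E\cap B|,\qquad|B\setminus E|\leq C/\Theta.
\end{equation}
The second inequality follows from the first and \eqref{eq:relisop}, since for large $\Theta$ the minimum in \eqref{eq:relisop} cannot be $|E\cap B|$. Set
\[
k_1=20R_0+1,\qquad H=\frac1{12k_1\log N}.
\]

\medskip\noindent\emph{Step 2: good points and good shells.}
By the maximum principle, $Z$ meets every sphere $\{|x|=s\}$, $s<1$. Apply the one-dimensional weak maximal inequality to the image of $\mu$ under $x\mapsto|x|$. We find $x_0\in Z$, with $|x_0|<1/4$, such that
\begin{equation}\label{eq:x0}
\mu(B(x_0,s))\leq C\mu(B)s\leq C_1\Theta^{-1}H^{n-2}s,\qquad\forall\,s>0.
\end{equation}
Put $\eta=48k_1C_1/\Theta$. Thus $\eta$ is small, while $\Theta\eta$ is a constant. We call a point $y$ \emph{good} if $\mu(B(y,s))\leq\eta s^{n-1}$ for all $s\geq H$, and \emph{bad} otherwise. The point $x_0$ is good. If $y\in\frac12B$ is good, then
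\begin{equation}\label{eq:dense}
|B(y,s)\setminus E|\leq C\eta s^n,\qquad\forall\,s\in[H,1/4].
\end{equation}
Indeed, by \eqref{eq:relisop} the density of $E$ in $B(y,s)$ is within $C\eta$ of $0$ or of $1$. It is continuous in $s$, and it is close to $1$ for $s=1/4$ by \eqref{eq:small}.

We call an integer $i\geq0$ good if all points of the shell $\{iH\leq|y-x_0|\leq(i+1)H\}$ are good. We claim that, for every integer $k\geq1$,
\begin{equation}\label{eq:shells}
\text{at most $k/2$ of the integers $0\leq i<k_1k$ are not good.}
\end{equation}
Let $R=k_1kH$. Each bad point $y$ with $|y-x_0|\leq R$ has a radius $s\geq H$ such that $\mu(B(y,s))>\eta H^{n-2}s$. Necessarily $s<R$: otherwise $B(y,s)\subset B(x_0,2s)$, against \eqref{eq:x0}. By Vitali's lemma, these points are covered by balls $B(y_m,5s_m)$, where the $B(y_m,s_m)$ are disjoint balls of this type, contained in $B(x_0,2R)$. By \eqref{eq:x0}, $\sum s_m\leq2R/(48k_1)=kH/24$. The ball $B(y_m,5s_m)$ meets at most $10s_m/H+2\leq12s_m/H$ shells, and \eqref{eq:shells} follows.

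\medskip\noindent\emph{Step 3: rates of growth.}
Define
\[
m(r)=\log\sup_{B(x_0,r)}|u|,\qquad\beta_i=m(iH)-m((i-1)H).
\]
Let $i_0$ maximize $\beta_i$ over $4\leq i\leq12$. Given $i_j$, let $i_{j+1}$ maximize $\beta_i$ over $i_j<i\leq i_j+k_1$. Put $\nu_j=\beta_{i_j}$. We continue up to $j=k_*:=\lceil\log N\rceil$. Since $(12+k_1k_*)H\leq1/4$, all the balls used below lie in $\frac12B$. Lemma \ref{l:growth} on $B(x_0,12H)$ and \eqref{eq:dense} give
\begin{equation}\label{eq:start}
\nu_0\geq\tfrac19\big(m(12H)-m(3H)\big)\geq c\log(1/\eta)-C.
\end{equation}
We claim that there exist constants $C_0,\nu_*>1$ such that, if $j<k_*$ and $\nu_j\geq\nu_*$, then
\begin{equation}\label{eq:step}
\nu_{j+1}\geq\nu_j/C_0\quad\text{always},\qquad\quad\nu_{j+1}\geq e^2C_0\,\nu_j\quad\text{if $i_j$ is good}.
\end{equation}

Write $i=i_j$ and let $r\in[iH,(i+1)H]$. By the maximum principle, there is $y$ with $|y-x_0|=r$ and $|u(y)|=e^{m(r)}$. Let $U_y=y+10H\cdot U$ and $K_y=y+10H\cdot K$. Since $2U_y\subset B(x_0,(i+k_1)H)$, inequality \eqref{eq:index} gives
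\begin{equation}\label{eq:localindex}
N(U_y)\leq C(1+\nu_{j+1}).
\end{equation}
Let $B'$ be the ball of radius $H$ whose center is obtained by moving $y$ a distance $3H$ towards $x_0$. Then $B'\subset K_y\cap B(x_0,(i-1)H)$ and $y\in4B'\subset U_y$. Therefore
\begin{equation}\label{eq:inner}
\nu_j\leq m(r)-\log\sup_{B'}|u|\leq2N(U_y).
\end{equation}
With \eqref{eq:localindex}, this proves the first part of \eqref{eq:step} and determines $C_0$.

Assume now that $i$ is good, and fix an integer $L\geq2e^2C_0/\gamma$. Since $\beta_{i+1}\leq\nu_{j+1}$, we can choose $r$ above so that
\[
m(r+H/L)\leq m(r)+\nu_{j+1}/L.
\]
Let $B''=B(y,H/(2L))$, and fix a constant $\eps<\frac12|B'||B''|/|K_y|^2$. The point $y$ is good. Hence, by \eqref{eq:Theta} and \eqref{eq:dense}, Lemma \ref{l:transfer} applies in $U_y$ after rescaling, with $C\eta$ in place of $\eta$, provided that $\Theta$ is large. By Fubini's theorem, there is $z\in B'$ such that $|u|\leq e^T|u(z)|$ on at least half of $B''$. As $\Theta\eta$ is a constant, \eqref{eq:localindex} gives $T\leq C(\log(2+\nu_{j+1}))^{n-1}$. Theorem \ref{t:LM}(i) in $2B''$, together with \eqref{eq:inner}, yields
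\[
m(r)\leq C+\gamma\big(T+m(r)-\nu_j\big)+(1-\gamma)\big(m(r)+\nu_{j+1}/L\big).
\]
In other words,
\[
\gamma\nu_j\leq C\big(\log(2+\nu_{j+1})\big)^{n-1}+\nu_{j+1}/L.
\]
If $\nu_{j+1}<e^2C_0\nu_j$, the last term is at most $\gamma\nu_j/2$, and then $\nu_j$ is bounded by a constant. Taking $\nu_*$ larger than this constant proves \eqref{eq:step}.

\medskip\noindent\emph{Step 4: conclusion.}
For large $\Theta$ we have $\nu_0\geq\nu_*$, by \eqref{eq:start}. The distinct integers $i_0,\dots,i_{k-1}$ are smaller than $k_1k$, so at least half of them are good, by \eqref{eq:shells}. By induction on $k$, \eqref{eq:step} gives $\nu_k\geq e^k\nu_0$ for all $k\leq k_*$. In particular $\nu_{k_*}>N$. On the other hand, $iH\leq2(i-1)H$ for $i\geq2$, so that $\nu_{k_*}\leq N$ by the definition of the doubling index. This is the desired contradiction.
\end{proof}

\section{Upper bound for the heat content}\label{s:global}

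In this section, constants depend on $(M,g)$. Let $\varphi$ be an eigenfunction with eigenvalue $\lambda>0$, and let $\delta$ be the Riemannian distance from $\{\varphi\leq0\}$.

\begin{prop}\label{p:strip}
For every measurable $E\subset\{\varphi>0\}$ and every $r>0$,
\[
|E\cap\{\delta<r\}|\leq C\big(\log(2+\lambda)\big)^{n-2}\min\{r,\lambda^{-1/2}\}\,P(E).
\]
\end{prop}

\begin{proof}
Let $r_0=\eps_0\lambda^{-1/2}$, where $\eps_0$ is a small constant. Let $\varphi(x)\leq0$ and $r\leq r_0$. The solution of $\Delta v+\lambda v=0$ in $B(x,2r)$ with boundary value $1$ satisfies $1\leq v\leq2$, and $|\nabla v|\leq C/r$ on $B(x,3r/2)$. The quotient $u=\varphi/v$ solves $\mathrm{div}_g(v^2\nabla u)=0$. In normal coordinates, it is thus a solution in $B(x,r)$ in the sense of Section \ref{s:doubling}, with $\Gamma=\Gamma(M,g)$.

By \cite{DF88}, $\sup_{2B}|\varphi|\leq e^{C\sqrt\lambda}\sup_B|\varphi|$ for all geodesic balls $B$. Hence the doubling index of $u$ is at most $C(1+\sqrt\lambda)$, and Theorem \ref{t:local} gives
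\begin{equation}\label{eq:ball}
|E\cap B(x,r)|\leq C\big(\log(2+\lambda)\big)^{n-2}r\,P(E,B(x,r)).
\end{equation}

It is classical that $\delta<C_2\lambda^{-1/2}$ on $M$, for a constant $C_2$, by domain monotonicity of Dirichlet eigenvalues. Inequality \eqref{eq:ball} extends to $r_0\leq r\leq2C_2\lambda^{-1/2}$, because in this range
\[
|E\cap B(x,r)|\leq C|E\cap B(x,r_0)|+Cr\,P(E,B(x,r)).
\]
This is clear if $E$ fills half of $B(x,r_0)$, and follows from \eqref{eq:relisop} otherwise.

For $r\leq C_2\lambda^{-1/2}$, cover $\{\delta<r\}$ by balls of radius $2r$, centered in $\{\varphi\leq0\}$ and with bounded overlap, and add the inequalities \eqref{eq:ball}. For larger $r$ the set $\{\delta<r\}=M$ does not change.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:heat} and \ref{t:cheeger}]
We may assume that $\varphi>0$ on $\Omega$. Letting $r\to\infty$ in Proposition \ref{p:strip} proves Theorem \ref{t:cheeger}.

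On $\Omega$, the function $\delta$ is the distance from $\partial\Omega$. Thus $p_\Omega(t,x)$ is at most the probability that Brownian motion started at $x$ leaves $B(x,\delta(x))$ by time $t$. On a closed manifold, the standard Gaussian estimate for exit times bounds this probability by $Ce^{-c\delta(x)^2/t}$. Integrating over the level sets of $\delta$, we get
\[
Q_\Omega(t)\leq C\int_0^\infty|\Omega\cap\{\delta<r\}|\,\frac rt\,e^{-cr^2/t}\,dr\leq C\big(\log(2+\lambda)\big)^{n-2}\sqrt t\,P(\Omega).
\]
Since $P(\Omega)\leq\area(\partial\Omega)$, this proves Theorem \ref{t:heat}.
\end{proof}

\section{A perforated domain with small boundary}\label{s:domain}

From now on $n\geq3$, and constants depend only on $n$. We denote by $\lambda_1(D)$ the first Dirichlet eigenvalue of $D$.

\begin{prop}\label{p:domain}
Let $\Lambda$ be a sufficiently large power of $2$. There exist $R\leq\Lambda^C$, a $1$-Lipschitz function $F:\R^n\to\R$ and a component $D$ of $\{F>\frac14\}$ with the following properties. Here, for $0\leq s\leq\frac1{20}$, $D_s$ is the component of $\{F>\frac14-s\}$ containing $D$.
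\begin{itemize}
\item[(i)] $|\partial^\alpha F|\leq C^{|\alpha|}\alpha!$ for $|\alpha|\geq1$, and $|\nabla F|\geq c$ on $\{\frac16\leq F\leq\frac13\}$. Moreover $D_s\subset B(0,R/10)$.
\item[(ii)] $\area(\partial D)\leq C\Lambda^{2-n}\sqrt{\lambda_1(D)}\,|D|$.
\item[(iii)] If $0<s\leq\frac1{60}$, every point of $D_{3s}\setminus D_{2s}$ is joined to $\partial B(0,R)$ by a curve in $\bar B(0,R)$ along which $\dist(\cdot,D_s)\geq s$, and on which the integral of $1/\dist(\cdot,D_s)$ with respect to arc length is at most $C_s\Lambda$.
\end{itemize}
\end{prop}

By (i), $\partial D$ has a two-sided tubular neighborhood of width $c$. The set $D_s$ is obtained by adding to $D$ a collar of gradient lines of $F$, of width comparable to $s$.

\subsection{The network of tubes}

Define $J$ by $2^J=\Lambda^{n-2}$. Let $K_*=[0,4^J]^n$ and $\mathcal C_{-J}=\{K_*\}$. For $-J<k\leq J$, let $\mathcal C_k^+$ be the family of closed cubes of side $4^{-k}$ obtained by dividing each cube of $\mathcal C_{k-1}$ into $4^n$ children. If $k\leq0$, set $\mathcal C_k=\mathcal C_k^+$. If $k\geq1$, form $\mathcal C_k$ by keeping any $2\cdot4^{n-2}$ children of each cube of $\mathcal C_{k-1}$. In both cases,
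\begin{equation}\label{eq:number}
4^{-k(n-1)}\,\#\mathcal C_k^+\leq8\cdot2^{-|k|}\,|K_*|.
\end{equation}
Set
\[
\Lambda_k=2^{-\lfloor|k|/(2n)\rfloor}\Lambda,\qquad\text{so that}\qquad\Lambda_k\geq\Lambda^{1/2},\qquad\sum_k\Lambda_k\leq C\Lambda.
\]
A \emph{tube of generation $k$} is the closed neighborhood of width $4^{-k}/\Lambda_k$, for the sup-norm, of a one-dimensional edge of a cube of $\mathcal C_k^+$. Let $X$ be the union of all the tubes, of the cubes of $\mathcal C_J$, and of the closure of $\R^n\setminus K_*$.

By \eqref{eq:number}, and since $\Lambda_k^{2-n}\leq2^{|k|/2}\Lambda^{2-n}$, the sum of the boundary areas of all these pieces is at most
\begin{equation}\label{eq:areaX}
C|K_*|\Big(\sum_k2^{-|k|}\Lambda_k^{2-n}+2^{-J}+4^{-J}\Big)\leq C\Lambda^{2-n}|K_*|.
\end{equation}
Moreover, for large $\Lambda$,
\begin{equation}\label{eq:volX}
|X\cap K_*|\leq C|K_*|\Big(\sum_k\Lambda_k^{1-n}+8^{-J}\Big)\leq\tfrac12|K_*|.
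\end{equation}

\begin{lem}\label{l:poincare}
One has $\lambda_1(\R^n\setminus X)\geq c$.
\end{lem}

\begin{proof}
Fix a unit cube $q\in\mathcal C_0$, and let $\mu$ be the normalized Lebesgue measure on the cubes of $\mathcal C_J$ contained in $q$. For $0\leq k\leq J$, a cube of $\mathcal C_k$ has mass at most $4^{-k(n-3/2)}$. It follows that $\mu(B(x,r))\leq Cr^{n-3/2}$ for all $x$ and $r$. Hence $\iint|x-x'|^{2-n}d\mu(x)\,d\mu(x')\leq C$. By the composition formula for Riesz kernels, the function $y\mapsto\int|x-y|^{1-n}d\mu(x)$ has $L^2$ norm at most $C$.

Let $f\in C_c^\infty(\R^n\setminus X)$, with mean $f_q$ on $q$. We integrate the inequality
\[
|f(x)-f_q|\leq C\int_q|\nabla f(y)|\,|x-y|^{1-n}\,dy
\]
against $\mu$, and obtain $|f_q|\leq C\|\nabla f\|_{L^2(q)}$. By Poincar\'e's inequality, $\|f\|_{L^2(q)}\leq C\|\nabla f\|_{L^2(q)}$. It remains to square and sum over $q$.
\end{proof}

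\subsection{Smoothing and proof of Proposition \ref{p:domain}}

Dilate the whole construction by the factor $S=4^J\Lambda$, keeping the same names for the sets. Then $X$ is a union of closed unit cubes of the integer lattice. Set $R=10\sqrt n\,4^JS$, so that $R\leq\Lambda^C$. Let $d=\dist(\cdot,X)$, and let $F$ be the convolution of $d$ with a centered Gaussian of small variance $\eps^2$, depending only on $n$. Then $F$ is $1$-Lipschitz, it satisfies the derivative bounds in (i), and $|F-d|\leq\frac1{100}$. In particular $D_s$ lies at distance at least $\frac16$ from $X$, and hence in $B(0,R/10)$.

To bound the gradient from below, let $V(x)=(\sin2\pi x_1,\dots,\sin2\pi x_n)$. A point $y\in X$ nearest to $x$ is the projection of $x$ on a lattice cube, so each $y_i$ is either $x_i$ or an integer. Therefore, almost everywhere on $\{\frac18\leq d\leq\frac38\}$,
\[
\nabla d(x)\cdot V(x)=\frac1{d(x)}\sum_i(x_i-y_i)\sin2\pi(x_i-y_i)\geq c.
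\]
Since $V$ is Lipschitz, $\nabla F\cdot V\geq c-C\eps$ on $\{\frac16\leq F\leq\frac13\}$. This proves (i), if $\eps$ is small enough.

By (i), the level set $\{F=\frac14\}$ has bounded area in each lattice cube. It meets only cubes which touch $X$ without being contained in it. Thus its area is at most $C\Lambda^{2-n}|K_*|/S$, by the dilated form of \eqref{eq:areaX}. On the other hand, $\{F>\frac14\}$ contains the ball of radius $\frac15$ about the center of each lattice cube not contained in $X$. Its volume is then at least $c|K_*|$, by \eqref{eq:volX}. The components of $\{F>\frac14\}$ have disjoint boundaries, so one of them, $D$, satisfies
\[
\area(\partial D)\leq C\Lambda^{2-n}S^{-1}|D|.
\]
By Lemma \ref{l:poincare}, $\lambda_1(D)\geq cS^{-2}$. This proves (ii).

We turn to (iii), and call \emph{cost} the integral appearing there. A point of $D_{3s}\setminus D_{2s}$ satisfies $\frac15<F\leq\frac14-2s$. Follow $-\nabla F$ until $F=\frac16$, and then move straight to a nearest point of $X$. This path has bounded length and stays in $\{F\leq\frac14-2s\}$, hence at distance at least $s$ from $D_s$.

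The rest of the curve stays in $X$. If we are in a tube, we move straight to the nearest point of its central edge. If we are in a cube of $\mathcal C_J$, we move to its center and then to one of its vertices. Either move costs at most $C\log R$. From an edge of a cube of $\mathcal C_k^+$, we reach a vertex of its parent by following a bounded number of edges of generation $k$, at cost at most $C\Lambda_k$. Repeating this for decreasing $k$, we reach a vertex of $K_*$, at total cost at most $C\sum_k\Lambda_k\leq C\Lambda$. Finally, from any point outside the interior of $K_*$, we follow a half-line along which the distance from $K_*$ grows at unit speed, until we reach $\partial B(0,R)$. This costs at most $C\log R\leq C\Lambda$, and (iii) is proved.\qed

\section{Spherical harmonics and proof of Theorem \ref{t:sharp}}\label{s:sphere}

Let $\mathcal E_\ell$ be the eigenspace of $\Sph^n$ with eigenvalue $\lambda=\ell(\ell+n-1)$, where $\ell$ is large. Let $\Lambda$ be the largest power of $2$ not exceeding $c_0\log\ell$, where the constant $c_0$ will be chosen in Lemma \ref{l:approx}. Let $D$ and $R$ be given by Proposition \ref{p:domain}. Notice that $R\leq(\log\ell)^C$, and that $cR^{-2}\leq\lambda_1(D)\leq C$ by (i).

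Fix $o\in\Sph^n$, and identify $B(0,2R)$ with a subset of the sphere through $x\mapsto\exp_o(ax)$. When $a$ is within a factor $2$ of $\sqrt{\lambda_1(D)/\lambda}$, we have $aR\to0$ as $\ell\to\infty$. The round metric, divided by $a^2$, is then uniformly close to the Euclidean one in this chart. By continuity, we can choose $a$ in this range so that the first Dirichlet eigenvalue of $D$, for the round metric, is exactly $\lambda$. Let $\psi>0$ be the corresponding eigenfunction, with $\max\psi=1$.

In the coordinates $x$, the equation for $\psi$ has uniformly analytic coefficients, since $a^2\lambda\leq C$. By (i), $\partial D$ can be locally flattened by uniformly analytic charts. The theorem of Morrey and Nirenberg on analyticity up to the boundary \cite{MN57}, whose constants depend only on such bounds and on ellipticity, gives $|\partial^\alpha\psi|\leq C^{|\alpha|+1}\alpha!$ on $\bar D$. Hence there is a constant $s\in(0,\frac1{60}]$ such that $\psi$ extends to a solution of $(\Delta+\lambda)\psi=0$ on $D_{3s}$, with $C^2$ norm at most $C$ in the coordinates $x$. We fix this value of $s$.

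\subsection{Quantitative approximation}

\begin{lem}\label{l:approx}
If $c_0$ is small enough, then for all large $\ell$ there exists $\varphi\in\mathcal E_\ell$ such that $\|\varphi-\psi\|_{L^2(D_s)}\leq e^{-\ell^{1/3}}$.
\end{lem}

\begin{proof}
Norms and integrals refer to the round metric. Let $f\in L^2(\Sph^n)$ have norm one, vanish outside $D_s$, and be orthogonal to $\mathcal E_\ell$. By duality, it suffices to prove that $|\int f\psi|\leq e^{-\ell^{1/3}}$. Let $w_0\perp\mathcal E_\ell$ solve $(\Delta+\lambda)w_0=f$. The eigenvalues of the sphere are integers, so $\|w_0\|_{L^2}\leq1$.

Let $(\theta,\omega)\in(0,\pi)\times\Sph^{n-1}$ be polar coordinates at $o$, and set $\theta_0=aR/10\geq c/\ell$. On the cap $\{\theta>\theta_0\}$ we have $f=0$. Expand $w_0$ there in spherical harmonics $Y_k(\omega)$ of degree $k$. Each term is a solution which is regular at $\theta=\pi$. If $k\leq\ell$, it is therefore a multiple of
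\[
\sin^k\theta\;C_{\ell-k}^{k+(n-1)/2}(\cos\theta)\,Y_k(\omega)\in\mathcal E_\ell,
\]
where $C_j^\beta$ are the Gegenbauer polynomials. Let $h\in\mathcal E_\ell$ be the sum of the terms with $k\leq\ell$. The cap contains a hemisphere and $h^2$ is even, so $\|h\|_{L^2}^2\leq2$. The function $w=w_0-h$ solves $(\Delta+\lambda)w=f$, has $L^2$ norm at most $3$, and contains only degrees $k>\ell$ on the cap.

We first show that $w$ is exponentially small away from $o$. For $k>\ell$ one has $k(k+n-2)\geq\lambda$. Thus $I(\theta)=\int_{\Sph^{n-1}}w(\theta,\omega)^2\,d\omega$ satisfies
\[
I''+(n-1)\cot\theta\;I'\geq2\lambda\cot^2\theta\;I\qquad\text{on }(\theta_0,\pi).
\]
The function $\sin^{n-1}\theta\;I'$ is non-decreasing and tends to $0$ at $\pi$, so $I'\leq0$. Consequently $I''\geq(\ell/(2\theta_0))^2I$ on $(\theta_0,2\theta_0]$, and
\[
\cosh(\ell/4)\,I(2\theta_0)\leq I(3\theta_0/2)\leq C\theta_0^{-n}.
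\]
Since $I$ is non-increasing, interior estimates give $|w|\leq e^{-\ell/10}$ on $\{\theta\geq3\theta_0\}$.

We now propagate this bound along the tubes. Let $x\in D_{3s}\setminus D_{2s}$. On the curve of Proposition \ref{p:domain}(iii), choose points $z_0=x,z_1,\dots,z_m$ with
\[
|z_m|=R,\qquad|z_{i+1}-z_i|\leq\tfrac1{100}\dist(z_i,D_s),\qquad m\leq C\Lambda.
\]
Let $B_i$ be the geodesic ball with center $z_i$ and radius $r_i=\frac a{10}\dist(z_i,D_s)$. Then $B_i\subset2B_{i+1}$ and $B_m\subset\{\theta\geq3\theta_0\}$. Moreover $f=0$ on $8B_i$, and $r_i\geq\ell^{-C}$, so interior estimates give $|w|\leq\ell^C$ on $4B_i$. Apply the three-ball inequality to the harmonic function $e^{\sqrt\lambda\,\tau}w$ on $\Sph^n\times\R$. Since $r_i\sqrt\lambda\leq CR$, we get, for a constant $\vartheta\in(0,1)$,
\[
\sup_{2B_i}|w|\leq e^{CR}\Big(\sup_{B_i}|w|\Big)^\vartheta\Big(\sup_{4B_i}|w|\Big)^{1-\vartheta}.
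\]
Iterating along the chain, we find $|w(x)|\leq\ell^C\exp(CR-\vartheta^m\ell/10)$. As $m\leq Cc_0\log\ell$, we can choose $c_0$ so that $\vartheta^m\geq\ell^{-1/2}$. Then $|w|\leq e^{-\sqrt\ell/20}$ on $D_{3s}\setminus D_{2s}$, for large $\ell$.

Finally, let $\chi\in C_c^\infty(D_{3s})$ be equal to $1$ on $D_{2s}$, with bounded $C^2$ norm in the coordinates $x$. Then
\[
\left|\int f\psi\right|=\left|\int_{D_{3s}\setminus D_{2s}}w\,(\Delta+\lambda)(\chi\psi)\right|\leq\ell^Ce^{-\sqrt\ell/20}\leq e^{-\ell^{1/3}}.\qedhere
\]
\end{proof}

\subsection{Stability of the nodal domain}

We work again in the coordinates $x$. Let $\varphi$ be given by Lemma \ref{l:approx}. By interior estimates,
\begin{equation}\label{eq:C1}
\|\varphi-\psi\|_{C^1(D_{s/2})}\leq\ell^Ce^{-\ell^{1/3}}.
\end{equation}

We compare this error with the size of $\psi$. For a small constant $c$, the set of points of $D$ at distance at least $c$ from $\partial D$ is connected, by the tubular neighborhood property. It contains the maximum point of $\psi$, because $\nabla\psi$ is bounded, and it is covered by $CR^n$ balls of radius $c/10$. Harnack's inequality gives $\psi\geq e^{-CR^n}$ on this set. Hopf's barrier in the interior tangent balls then gives
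\[
\psi\geq\sigma\min\{1,\dist(\cdot,\partial D)\}\quad\text{in }D,\qquad\text{with }\sigma=e^{-CR^n}\geq e^{-(\log\ell)^C}.
\]
Recall that $\psi$ has bounded second derivatives. In the two-sided neighborhood $W$ of $\partial D$ of width $c\sigma$, the inward normal derivative of $\psi$ is therefore at least $\sigma/2$, and its tangential derivatives are at most $C\sigma$. Furthermore $\psi\leq-c\sigma^2$ on the outer boundary of $W$, and $\psi\geq c\sigma^2$ on $D\setminus W$.

The right-hand side of \eqref{eq:C1} is $o(\sigma^2)$. Hence $\varphi$ has the same properties, with slightly worse constants. Its zero set in $W$ is thus a smooth normal graph over $\partial D$, with bounded slope. This graph bounds a domain $\Omega$, diffeomorphic to $D$, on which $\varphi>0$. So $\Omega$ is a nodal domain of $\varphi$, and
\[
\area(\partial\Omega)\leq C\,\area(\partial D),\qquad|\Omega|\geq|D|-C\sigma\,\area(\partial D)\geq\tfrac12|D|.
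\]
Returning to the round metric, and using Proposition \ref{p:domain}(ii), we conclude that
\[
\frac{\area(\partial\Omega)}{|\Omega|}\leq\frac Ca\,\Lambda^{2-n}\sqrt{\lambda_1(D)}\leq\frac{C\sqrt\lambda}{(\log\lambda)^{n-2}}.
\]
This is the first inequality of Theorem \ref{t:sharp}. The second one follows from \eqref{eq:lower}.\qed

\end{document}
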